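\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Em}{E_{\min}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Multi-solitons of the three-dimensional Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
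We prove that the Gross--Pitaevskii equation
$$
\sqrt2\,i\,\partial_tu+\Delta u+(1-|u|^2)u=0,\qquad x\in\R^3,
$$
has solutions which split as $t\to+\infty$, without any radiation, into an arbitrary number $N$ of travelling waves. The waves are minimizers of the energy at fixed momentum, and each is recovered within its connected component of minimizers. Apart from countably many excluded values of the size of the momentum, the only requirement is that the $N$ velocities be distinct.

We transpose the construction given by Eychenne for the algebraically decaying solitons of the fractional KdV equation. Two obstacles appear: the waves are not known to be unique or non-degenerate, and the monotonicity formulas of KdV type are not available. We show that the energy of an almost minimizer outside a ball of radius $R$ is bounded by its energy defect plus $R^{-3+}$, and that a localized action of Morawetz type grows backward in time with an exponent strictly smaller than $3$.
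\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Gross--Pitaevskii equation}
This paper is concerned with the equation
\begin{equation}\label{GP}
\sqrt2\,i\,\partial_tu+\Delta u+(1-|u|^2)u=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
with $u\to1$ at spatial infinity. It is the basic model for Bose--Einstein condensates and superfluids. The factor $\sqrt2$ fixes the unit of time so that the speed of sound is $1$. Throughout, we write
$$
u=1+v,\qquad v=\frac{a}{\sqrt2}+i\beta,\qquad \eta=\eta(u)=|u|^2-1=\sqrt2\,a+|v|^2,
$$
with $a$ and $\beta$ real. The energy and the momentum
$$
E(u)=\int e(u),\quad e(u)=\frac12|\nabla u|^2+\frac14\eta^2,\qquad P(u)=\int a\nabla\beta\in\R^3
$$
are formally conserved. The energy space is
$$
X=\{u=1+v:\ v\in L^6,\ \nabla v\in L^2,\ \eta(u)\in L^2\},
$$
with the distance $d(u,\tilde u)=\|\nabla u-\nabla\tilde u\|_{L^2}+\|\eta(u)-\eta(\tilde u)\|_{L^2}$. The momentum is well defined on $1+H^1$ and has a natural extension to $X$, see \cite{CM}.

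The Cauchy problem is globally well-posed in $1+H^1$ by B\'ethuel and Saut \cite{BS}, and higher Sobolev regularity is propagated. G\'erard \cite{Ge} proved that every datum in $X$ gives rise to a solution in $C(\R:X)$, with constant energy. For small localized perturbations of the constant state, scattering is due to Gustafson, Nakanishi and Tsai \cite{GNT}.

\subsection{Travelling wave solutions}
Large solutions need not disperse, because \eqref{GP} has travelling waves $Q(x-ct)$, $c\in\R^3$. Jones and Roberts \cite{JR} computed a branch of them, which consists of vortex rings when the speed is small. Existence proofs were given by B\'ethuel, Orlandi and Smets \cite{BOS}, by B\'ethuel, Gravejat and Saut \cite{BGSa}, and for every subsonic speed by Mari\c s \cite{Ma}.

We consider the waves that minimize the energy at fixed momentum. For $q\ge0$ and a unit vector $\mathbf e$, let
$$
\Em(q)=\inf\{E(u):\ u\in X,\ P(u)\cdot\mathbf e=q\}.
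$$
This does not depend on $\mathbf e$. For $p\ne0$, let $\cG(p)$ be the set of minimizers corresponding to $q=|p|$ and $\mathbf e=p/|p|$. The next statement gathers what we use about these sets. The first three points are in \cite[Theorem 1.1]{CM}, and the last one is in \cite{Gr}.

\begin{theorem}[\cite{CM,Gr}]\label{th:known}
There exists $q_0>0$ such that the following holds whenever $|p|>q_0$.
\begin{enumerate}
\item (\emph{Minimal energy}) The function $\Em$ is concave and increasing on $[0,\infty)$, and tends to $+\infty$. It satisfies $\Em(q)\le q$, with strict inequality for $q>q_0$.
\item (\emph{Compactness}) The set $\cG(p)$ is not empty. If $u_k\in X$, $P(u_k)\cdot p/|p|\to|p|$ and $E(u_k)\to\Em(|p|)$, then a subsequence of $(u_k)$ converges in $X$, after translations, to an element of $\cG(p)$.\footnote{In \cite{CM} the convergence is that of $\nabla u_k$ and $|u_k|$ in $L^2$. Once the phase at infinity is fixed, it implies convergence for $d$, by the Sobolev and H\"older inequalities.}
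\item (\emph{Equation}) Each $Q\in\cG(p)$ is a travelling wave in the direction of $p$. Its speed lies between the right and left derivatives of $\Em$ at $|p|$.
\item (\emph{Decay}) Each $Q\in\cG(p)$ is smooth, and
\begin{equation}\label{decay}
|Q-1|\le C\langle x\rangle^{-2},\qquad |\nabla Q|+|\eta(Q)|\le C\langle x\rangle^{-3}.
\end{equation}
In particular $Q\in1+H^1$.
\end{enumerate}
\end{theorem}

By (1), $\Em$ is $1$-Lipschitz and strictly increasing. The \emph{energy defect}
$$
\dd(u)=E(u)-\Em(|P(u)|)
$$
is nonnegative on $X$, and therefore $P(Q)=p$ for $Q\in\cG(p)$.

We call $p\in\R^3$ \emph{admissible} if $|p|>q_0$ and $\Em$ is differentiable at $|p|$. By concavity, the second condition excludes at most countably many values of $|p|$. If $p$ is admissible, all the elements of $\cG(p)$ have the same velocity
$$
c(p)=\Em'(|p|)\frac p{|p|},\qquad 0<|c(p)|<1 .
$$

\begin{remark}
The sets $\cG(p)$ are orbitally stable \cite{CM}. Whether the minimizers are unique up to translations, or non-degenerate, is to our knowledge open in dimension three. In dimension two, Chiron and Pacherie \cite{CP} proved coercivity for a branch of waves of small speed.
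\end{remark}

\subsection{$N$-soliton solutions}
Solutions of \eqref{GP} are expected to decompose for large time into travelling waves and sound. The first question raised by this picture is whether a prescribed family of waves can occur at all as the asymptotic state of a solution.

On the line the equation is integrable, and such solutions are explicit \cite{ZS}. The stability of chains of dark solitons is due to B\'ethuel, Gravejat and Smets \cite{BGSm}, and Audiard \cite{Au} constructed one-dimensional multi-solitons for the more general Euler--Korteweg system. In dimension three, Jerrard and Smets \cite{JS} described several interacting vortex rings over finite times, in a singular limit. Ao, Huang, Liu and Wei \cite{AHLW} built configurations of several rings which move as a single travelling wave. We do not know of any earlier construction, in dimension two or higher, of a solution asymptotic to several waves with different velocities.

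Our main result provides such solutions in dimension three.

\begin{theorem}\label{th:main}
Let $N\ge2$, and let $p_1,\dots,p_N\in\R^3$ be admissible momenta whose velocities $c_j=c(p_j)$ are pairwise distinct. Let $Q_j\in\cG(p_j)$ and $0<\mu<3$. Then there exist a solution $U\in C(\R:X)$ of \eqref{GP}, constants $T_0,C_0>0$, and functions $x_j\in C^1([T_0,+\infty):\R^3)$ with $x_j'(t)\to c_j$ as $t\to+\infty$, with the following properties.

For each $j$ there are a compact connected set $\cC_j\subset\cG(p_j)$ containing $Q_j$, and elements $Q_j^t\in\cC_j$, $t\ge T_0$, such that
\begin{equation}\label{main1}
\Big\|\nabla U(t)-\sum_{j=1}^N\nabla Q_j^t(\cdot-x_j(t))\Big\|_{L^2}
+\Big\|\eta(U(t))-\sum_{j=1}^N\eta(Q^t_j)(\cdot-x_j(t))\Big\|_{L^2}\longrightarrow0
\end{equation}
as $t\to+\infty$. If $Q_j$ is isolated in $\cG(p_j)$ modulo translations, one can take $Q_j^t=Q_j$ for all $t$. Moreover, for $t\ge T_0$ and $R\ge1$,
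\begin{equation}\label{main2}
\int_{\{\min_j|x-x_j(t)|>R\}}e(U(t))\le C_0\big(R^{-\mu}+t^{-\mu}\big).
\end{equation}
In particular $E(U)=\sum_j\Em(|p_j|)$.
\end{theorem}

\begin{remark}
The velocities may point in any directions and may be arbitrarily close to each other. No symmetry is imposed. As in the orbital stability theorem of \cite{CM}, the profile is allowed to move within the set of minimizers, because uniqueness is not known. If $\cG(p_j)$ is finite modulo translations, the limit profile is the prescribed one.
\end{remark}

\begin{remark}
We obtain no rate in \eqref{main1}, and we do not prove that $U$ is unique. The proof does not cover dimension two. There the energy of a wave outside a ball of radius $R$ is of order $R^{-2}$, which is too large for our monotonicity formula.
\end{remark}

The construction of multi-solitons backward in time goes back to Merle \cite{Me} and Martel \cite{Mar}. It has been carried out for Schr\"odinger equations with zero background \cite{MM06}, for supercritical equations \cite{CMM}, for the Klein--Gordon equation \cite{CMu}, and for water waves with surface tension \cite{MRT}. Algebraic interactions were treated by Krieger, Martel and Rapha\"el for the Hartree equation \cite{KMR}, by Martel and Merle for the energy-critical wave equation \cite{MM16}, and by Eychenne for the fractional KdV equation \cite{Ey}. All these works use the coercivity of a linearized operator. C\^ote and Le Coz \cite{CLC} do without it, but they need exponential decay and large relative speeds.

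\subsection{Outline of the proof of Theorem \ref{th:main}}
The scheme is the one of \cite{Ey}. We solve \eqref{GP} backward from times $S_n\to+\infty$, starting from a sum of $N$ waves, and look for bounds on $[T_0,S_n]$ which are uniform in $n$. Two ideas of that paper make this possible in the presence of algebraic tails. First, the remainder is estimated through a one-sided inequality for a weighted combination of conserved quantities. Second, the resulting error on the velocities is not integrable in time, so the positions at time $S_n$ are selected by the topological argument of \cite{CMM}. The second idea is essential here, since we only know that the velocities converge, without any rate.

The commutator estimates that give monotonicity in \cite{Ey} are specific to equations of KdV type, where radiation moves to one side of the solitons. Sound moves in all directions. We use instead the action $E-\int\mathbf b(x/t)\cdot a\nabla\beta$, with a correction of lower order, where $\mathbf b=c_j$ near $c_j$ and $\mathbf b(y)\approx y$ between the waves. Weights that are linear in $x/t$ between solitons were introduced in \cite{MM16}. Our weight is a radial multiplier in the manner of Morawetz \cite{Mo}. For the natural choice of the correction, the action may grow backward in time with exponent exactly $3$, which matches the energy $t^{-3}$ of the tails and is therefore useless. A small change of the correction lowers the exponent to some $\kappa<3$ (Lemma \ref{lem:Mor}).

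It remains to replace coercivity. The time derivative of the action only involves the solution far from the waves. We prove that this exterior part is controlled linearly by the energy defect, whether or not the minimizers are degenerate (Proposition \ref{prop:tail}). The proof applies to almost minimizers the convolution method used for exact waves in \cite{BL,dBS,Gr}. Near the waves we only need the compactness of minimizing sequences, as in Cazenave and Lions \cite{CL}.

Section \ref{sec:cons} sets up the bootstrap and deduces the theorem from the bootstrap estimate. The weighted estimates are stated in Section \ref{sec:weight}, and the bootstrap estimate is proved in Section \ref{sec:boot}. The remaining proofs are in the appendices.

\subsection{Notation}
\begin{enumerate}
\item Integrals are over $\R^3$ unless a domain is given, and $B(x,R)$ is an open ball.
\item The constants $C$, and those in $O(\cdot)$, may depend on the $Q_j$ and on $\mu$. They do not depend on $t$, $n$, or the parameters $\eps,\delta,T_0,\lambda$ introduced below. Constants $C_\eps$ may also depend on $\eps$ and $\delta$.
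\item We write $y=x/t$. Functions of $y$ are differentiated with respect to $y$, and $Db(\xi,\xi)=\sum_{k,l}\partial_kb_l\,\xi_k\xi_l$.
\end{enumerate}

\section{Construction of the asymptotic $N$-soliton}\label{sec:cons}

\subsection{Modulation of the position}
Orthogonality conditions are of little use without information on the linearized operator. We locate a wave by a center of mass instead.

\begin{lemma}[Modulation]\label{lem:mod}
Let $p$ be admissible and $\cG=\cG(p)$. There exist $r_0,R_1>0$ and continuous maps $Y,\cV$ from $\cU=\{u\in X:\dist(u,\cG)<2r_0\}$ to $\R^3$ with the following properties.
\begin{enumerate}
\item $Y(u(\cdot-h))=Y(u)+h$, and the set $\cK=\{Q\in\cG:Y(Q)=0\}$ is compact.
\item If $\dist(u_k,\cG)\to0$, then $\dist(u_k(\cdot+Y(u_k)),\cK)\to0$ and $\cV(u_k)\to c(p)$.
\item Let $t\mapsto u(t)\in\cU$ be continuous in $1+H^1$ and $C^1$ in $1+L^2$. Then $Y(u(t))$ is $C^1$. Its derivative equals $\cV(u(t))$ at each time at which $u$ satisfies \eqref{GP} on $B(Y(u(t)),R_1)$.
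\item If $Q\in\cG$, and $\zeta\in C^\infty_c$ equals $1$ near $0$, then $Y\big(1+\zeta(\cdot/R)(Q-1)\big)=Y(Q)$ for $R$ large.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonzero real function $\varphi\in C_c^\infty(B(0,1))$ and set $\Phi(u)=\varphi*v$. By the Sobolev inequality, $\Phi$ is Lipschitz from $X$ to the space of continuous functions vanishing at infinity. For $Q\in\cG$ we have $\Phi(Q)\ne0$, because $Q-1$ is a nonzero element of $L^2$ and $\hat\varphi\neq0$ almost everywhere.

Since $\cG$ is compact modulo translations, $3\theta:=\inf_{\cG}\|\Phi(Q)\|_{L^\infty}$ is positive. For the same reason, the sets $\{|\Phi(Q)|>\theta/2\}$, $Q\in\cG$, have diameter at most some $R_2$. If $r_0$ is small and $u\in\cU$, the function $m=(|\Phi(u)|-\theta)_+^2$ is therefore nonzero, and its support has diameter at most $R_2$. We define
$$
Y(u)=\frac{\int x\,m}{\int m},\qquad \cV(u)=\frac{\int(x-Y(u))\,\dot m}{\int m},
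$$
where
$$
\dot m=2(|\Phi|-\theta)_+\frac{\operatorname{Re}(\overline\Phi\,\dot\Phi)}{|\Phi|},\qquad
\dot\Phi=\frac i{\sqrt2}\big(\Delta\varphi*v-\varphi*(\eta u)\big).
$$
The map $u\mapsto\dot\Phi$ is continuous from $X$ to $L^\infty$, so $Y$ and $\cV$ are continuous. They are respectively equivariant and invariant under translations.

Point (3) holds with $R_1=R_2+2$, by differentiation under the integral sign. Applied to $Q(\cdot-c(p)t)$, it gives $\cV=c(p)$ on $\cG$. Points (1) and (2) then follow from Theorem \ref{th:known}(2) and continuity. Finally, by \eqref{decay}, the truncation in (4) does not change $m$ when $R$ is large.
\end{proof}

We denote by $Y_j,\cV_j,\cK_j$ the objects associated with $p_j$. Translating $Q_j$ only shifts $x_j$ by a constant, so we may assume that $Q_j\in\cK_j$.

\subsection{Bootstrap setting}
Fix $\rho_1$ with $\max_j|c_j|<\rho_1<1$, and let $\kappa\in(2,3)$ be given by Lemma \ref{lem:Mor}. Increasing $\mu$ if necessary, we fix $\mu$ and $\gamma$ with
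$$
\kappa<\mu<2\gamma<3 .
$$
We take $r_0$ so small that Lemma \ref{lem:mod} and Proposition \ref{prop:tail} hold for all the $p_j$.

Let $\eps>0$ be small. In particular, the balls $B(c_j,2\eps)$ are disjoint and contained in $B(0,\rho_1)$. There exist $\delta\in(0,\eps/2)$ and a smooth function $\vartheta:[0,\infty)\to[0,\pi/2]$ such that
$$
\vartheta=0\ \text{ on }[0,\delta],\qquad \vartheta=\frac\pi2\ \text{ on }[\eps,\infty),\qquad \rho|\vartheta'(\rho)|+\rho^2|\vartheta''(\rho)|\le\eps .
$$
Indeed, it suffices to take a fixed transition function of $\log(\rho/\delta)/\log(\eps/\delta)$, with $\delta$ small enough. We set
$$
\chi_j(y)=\cos\vartheta(|y-c_j|)\quad(1\le j\le N),\qquad \chi_0(y)=\prod_{j=1}^N\sin\vartheta(|y-c_j|).
$$
Then $\sum_{i=0}^N\chi_i^2=1$. The derivatives of the $\chi_i$ are supported in the annuli $\delta\le|y-c_j|\le\eps$, where
\begin{equation}\label{chi}
|\nabla^k\chi_i(y)|\le C\eps\,|y-c_j|^{-k},\qquad k=1,2 .
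\end{equation}
For a solution $u=1+v$ and $t>0$, we define
$$
v_i=\chi_i(x/t)\,v,\qquad u_j=1+v_j,\qquad \Omega(t)=\R^3\setminus\bigcup_{j=1}^NB(c_jt,\delta t),\qquad \cE(t)=\int_{\Omega(t)}e(u(t)).
$$

Let $S_n\to+\infty$, with $S_n>T_0$, where $T_0$ is large. Fix $\zeta\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and let
$$
Q_{j,n}=1+\zeta\Big(\frac{4x}{\delta S_n}\Big)(Q_j-1).
$$
By \eqref{decay} we also have $|\operatorname{Re}(Q_j-1)|\le C\langle x\rangle^{-3}$. Hence, using Lemma \ref{lem:mod}(4),
\begin{equation}\label{data}
|E(Q_{j,n})-\Em(|p_j|)|+|P(Q_{j,n})-p_j|+d(Q_{j,n},Q_j)^2\le C_\eps S_n^{-3},\qquad Y_j(Q_{j,n})=0 .
\end{equation}
Let $\mathbb B$ be the product of $N$ closed unit balls of $\R^3$. For $\lambda=(\lambda_j)\in\mathbb B$, let $u=u^{n,\lambda}$ be the solution of \eqref{GP} with
$$
u(S_n,x)=1+\sum_{j=1}^N(Q_{j,n}-1)\Big(x-c_jS_n-\frac{\delta S_n}4\lambda_j\Big).
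$$
It is global, and $v$ is smooth in time with values in every $H^k$. The $j$-th term of the sum is supported in $B(c_jS_n,\delta S_n)$.

The bootstrap estimates at time $t$ are the following, for $1\le j\le N$:
\begin{gather}
\cE(t)\le t^{-\mu},\qquad \dist(u_j(t),\cG(p_j))\le r_0,\label{B1}\\
|x_j(t)-c_jt|\le\frac{\delta t}4,\qquad\text{where }x_j(t)=Y_j(u_j(t)).\label{B2}
\end{gather}
They hold at $t=S_n$, where $\cE=0$ and $x_j-c_jS_n=\delta S_n\lambda_j/4$. We define
$$
t^*=t^*(n,\lambda)=\inf\{t\in[T_0,S_n]:\ \eqref{B1}\text{ and }\eqref{B2}\text{ hold on }[t,S_n]\}.
$$

\begin{proposition}\label{prop:unif}
There exist $\eps$ and $T_0$ such that, for every $n$, we have $t^*(n,\lambda)=T_0$ for some $\lambda\in\mathbb B$.
\end{proposition}

This will be deduced from the next statement, which is proved in Section \ref{sec:boot}.

\begin{proposition}[Bootstrap estimate]\label{prop:boot}
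There exist $\eps,T_1,C_1>0$ such that, if $T_0\ge T_1$, then for all $n$, all $\lambda\in\mathbb B$ and all $t\in[t^*,S_n]$,
\begin{equation}\label{boot}
\cE(t)\le\frac12t^{-\mu},\qquad \dd(u_j(t))+|P(u_j(t))-p_j|\le C_1t^{-\mu}\quad(1\le j\le N).
\end{equation}
\end{proposition}

In the rest of this section, $\eps$ has the value given by this proposition.

\subsection{Modulation estimates}
Let $\cC_j$ be the connected component of $Q_j$ in $\cK_j$. It is compact.

\begin{lemma}\label{lem:omega}
There is a nonincreasing function $\omega$ with $\omega(t)\to0$ as $t\to+\infty$, independent of $n$, $\lambda$ and of $T_0$ large, such that for $t\in[t^*,S_n]$,
$$
\dist\big(u_j(t,\cdot+x_j(t)),\cC_j\big)+|x_j'(t)-c_j|\le\omega(t).
$$
\end{lemma}

\begin{proof}
By \eqref{boot} and Theorem \ref{th:known}(2), the distance from $u_j(t)$ to $\cG(p_j)$ tends to $0$ as $t\to+\infty$, uniformly in $n$ and $\lambda$. By \eqref{B2}, $u_j=u$ on $B(x_j(t),R_1)$ when $T_0$ is large. Hence $x_j'=\cV_j(u_j)$. Lemma \ref{lem:mod}(2) now gives the estimate with $\cK_j$ in place of $\cC_j$, for some function $\omega_1$.

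Let $r>0$. In a compact metric space, a component is the intersection of the open and closed sets that contain it. So there is an open and closed subset $\cK'$ of $\cK_j$ which contains $\cC_j$ and lies within distance $r$ of $\cC_j$. It is at positive distance from $\cK_j\setminus\cK'$. The path $s\mapsto u_j(s,\cdot+x_j(s))$, $s\in[t,S_n]$, is continuous and stays within $\omega_1(t)$ of $\cK_j$. It ends at $Q_{j,n}$, which is close to $Q_j$ by \eqref{data}. If $t$ is large enough, depending only on $r$, the path thus stays within $\omega_1(t)$ of $\cK'$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unif}}
We choose $T_0\ge T_1$ so large that $\omega(T_0)\le\min(r_0/2,\delta/8)$. By Proposition \ref{prop:boot} and Lemma \ref{lem:omega}, the inequalities \eqref{B1} are strict on $[t^*,S_n]$. Set
$$
z_j(t)=\frac4\delta\Big(\frac{x_j(t)}t-c_j\Big),
$$
so that \eqref{B2} reads $|z_j|\le1$, and $z_j(S_n)=\lambda_j$. We have $tz_j'=\frac4\delta(x_j'-c_j)-z_j$. If $t\in[t^*,S_n]$ and $|z_j(t)|=1$, this gives
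\begin{equation}\label{trans}
t\,\frac d{dt}|z_j|^2\le2\Big(\frac12-1\Big)=-1 .
\end{equation}

Fix $n$, and suppose that $t^*(\lambda)>T_0$ for all $\lambda\in\mathbb B$. Since \eqref{B1} is strict at $t^*$, we must have $\max_j|z_j(t^*)|=1$. By \eqref{trans}, $\max_j|z_j|<1$ on $(t^*,S_n]$, and $\max_j|z_j|>1$ at all times slightly smaller than $t^*$.

For $t_1\in(t^*,S_n]$, all the bootstrap inequalities are strict on $[t_1,S_n]$, so they persist under small changes of $\lambda$, by the continuity of the flow in $1+H^1$. The failure of \eqref{B2} at a given time slightly smaller than $t^*$ persists as well. Hence $t^*$ is a continuous function of $\lambda$. If $\lambda\in\partial\mathbb B$, then $t^*=S_n$ by \eqref{trans}. The map
$$
\lambda\longmapsto\big(z_j(t^*(\lambda))\big)_{1\le j\le N}
$$
is thus a continuous retraction of $\mathbb B$ onto its boundary. As $\mathbb B$ is a convex body of $\R^{3N}$, this contradicts Brouwer's theorem. \qed

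\subsection{Proof of Theorem \ref{th:main}}
We need the following form of weak continuity, proved in Appendix \ref{app:weak}.

\begin{lemma}\label{lem:weak}
Let $u^n\in C(\R:X)$ be solutions of \eqref{GP} with bounded energies. There exists a solution $U\in C(\R:X)$ such that, along a subsequence, $\nabla u^n(t)\rightharpoonup\nabla U(t)$ and $\eta(u^n(t))\rightharpoonup\eta(U(t))$ in $L^2$ for every $t\in\R$.
\end{lemma}

Let $u^n$ be the solutions provided by Proposition \ref{prop:unif}, and $x_j^n$ the corresponding positions. Their energies are bounded by \eqref{data}. Let $t\in[T_0,S_n]$.

On $B(c_jt,\delta t)$ we have $u^n=u^n_j$, and $\cE(t)\le t^{-\mu}$. Proposition \ref{prop:tail} and \eqref{boot} therefore give \eqref{main2} for $u^n$ and $x_j^n$, with a constant independent of $n$.

By Lemma \ref{lem:omega}, there are $Q_j^{t,n}\in\cC_j$ such that $u^n_j(t)$ is within $\omega(t)$ of $Q_j^{t,n}(\cdot-x_j^n(t))$. By \eqref{B2} and the compactness of $\cC_j$, the energy of the latter function outside $B(c_jt,\delta t)$ tends to $0$ as $t\to+\infty$, uniformly in $n$. Splitting $\R^3$ into the $N$ balls and $\Omega(t)$, we find that the left-hand side of \eqref{main1}, written for $u^n$, $Q_j^{t,n}$ and $x_j^n$, is bounded by a function $\omega_2(t)\to0$ independent of $n$.

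Let $U$ be given by Lemma \ref{lem:weak}. By \eqref{B2}, Lemma \ref{lem:omega} and the Arzel\`a--Ascoli theorem, we may assume that $x_j^n\to\bar x_j$ locally uniformly on $[T_0,\infty)$. The limit satisfies
$$
|\bar x_j(t+s)-\bar x_j(t)-c_js|\le s\,\omega(t),\qquad s\ge0 .
$$
For fixed $t$, a further subsequence of $Q_j^{t,n}$ converges to some $Q_j^t\in\cC_j$. By weak lower semicontinuity, \eqref{main1} and \eqref{main2} hold for $U$, with $\bar x_j$ in place of $x_j$.

Finally, let $x_j(t)=\int_0^1(\bar x_j(t+s)-c_js)\,ds$. This function is $C^1$, and $|x_j-\bar x_j|+|x_j'-c_j|\le2\omega$. Since $\cC_j$ is compact, \eqref{main1} and \eqref{main2} remain true for $x_j$, with a larger $C_0$. If $Q_j$ is isolated modulo translations, then $\cC_j=\{Q_j\}$. The value of $E(U)$ follows from \eqref{main1} and the conservation of the energy. \qed

\section{Weighted estimates}\label{sec:weight}

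\subsection{A virial identity}
Let $b:\R^3\to\R^3$ and $g:\R^3\to\R$ be smooth and compactly supported. For $t>0$ and $v=a/\sqrt2+i\beta\in H^1$, with $b$ and $g$ evaluated at $y=x/t$, we set
$$
M_{b,g}(v)=\int a\Big(b\cdot\nabla\beta+g\,\frac\beta t\Big)
$$
and
\begin{multline}\label{defQ}
\cQ_{b,g}(v)=\int\Big[Db(\nabla\beta,\nabla\beta)+\frac12Db(\nabla a,\nabla a)+\Big(g-\frac12\dv b\Big)\Big(|\nabla\beta|^2-a^2-\frac12|\nabla a|^2\Big)\\
-\frac12\Delta g\,\frac{\beta^2}{t^2}-a\Big((y\cdot\nabla)b\cdot\nabla\beta+(g+y\cdot\nabla g)\frac\beta t\Big)\Big].
\end{multline}

\begin{lemma}\label{lem:vir}
If $u=1+v\in C(\R:1+H^4)$ solves \eqref{GP}, then for $t>0$,
$$
\Big|t\frac d{dt}M_{b,g}(v)-\cQ_{b,g}(v)\Big|\le C\int(|Db|+|g|)\big(|a||v|^2+|v|^4\big)+\frac C{t^2}\int|\Delta(\dv b-g)|\,a^2 .
$$
\end{lemma}

\begin{proof}
Equation \eqref{GP} reads $\partial_ta=E_\beta$, $\partial_t\beta=-E_a$, where
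$$
E_\beta=-\Delta\beta+\eta\beta,\qquad E_a=-\frac12\Delta a+\frac\eta{\sqrt2}\Big(1+\frac a{\sqrt2}\Big).
$$
Let $k=\dv b-g$. An integration by parts gives
\begin{multline*}
t\frac d{dt}M_{b,g}=t\int b\cdot(E_\beta\nabla\beta+E_a\nabla a)+\int g\beta E_\beta+\int kaE_a\\
-\int a\Big((y\cdot\nabla)b\cdot\nabla\beta+(g+y\cdot\nabla g)\frac\beta t\Big).
\end{multline*}
The first three terms on the right-hand side are respectively equal to
\begin{gather*}
\int Db(\nabla\beta,\nabla\beta)+\frac12Db(\nabla a,\nabla a)-(\dv b)\,e(u),\qquad
\int g|\nabla\beta|^2-\frac{\Delta g}{2t^2}\beta^2+g\eta\beta^2,\\
\int\frac k2|\nabla a|^2-\frac{\Delta k}{4t^2}a^2+k\,\frac{\eta a}{\sqrt2}\Big(1+\frac a{\sqrt2}\Big).
\end{gather*}
We insert $\eta=\sqrt2a+|v|^2$. Up to terms bounded by $C(|a||v|^2+|v|^4)$, we may replace $\eta\beta^2$ by $0$, the factor multiplying $k$ in the last term by $a^2$, and $e(u)$ by
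\begin{equation}\label{e2}
e_2(v)=\frac12|\nabla\beta|^2+\frac14|\nabla a|^2+\frac12a^2 .
\end{equation}
Collecting the quadratic terms, except the one containing $\Delta k$, gives \eqref{defQ}.
\end{proof}

\subsection{A weighted estimate for the sound waves}
Given $K>1$ and $t>0$, let
$$
H(v)=\int\Big(\frac12|\nabla\beta|^2+\frac14|\nabla a|^2\Big)+\frac12\int_{|x|\le Kt}a^2 .
$$

\begin{lemma}\label{lem:Mor}
Let $0<\rho_1<1$. There exist $K>1$, $\kappa\in(2,3)$, $c_0>0$, and smooth functions $b,g$ supported in $\{|y|\le K\}$, with $b(y)=y$ and $g$ constant for $|y|\le\rho_1$, such that for all $t>0$ and $v\in H^1$,
$$
H(v)-M_{b,g}(v)\ge c_0H(v),\qquad \cQ_{b,g}(v)\le\kappa\big(H(v)-M_{b,g}(v)\big).
$$
\end{lemma}

The proof is given in Appendix \ref{app:Mor}.

\subsection{A weighted estimate for almost minimizers}

\begin{proposition}[Exterior coercivity]\label{prop:tail}
Let $p$ be admissible and $0<\gamma<\frac32$. If $r_0$ is small enough, there exists $C>0$ such that, for all $u\in1+H^1$ with $\dist(u,\cG(p))\le r_0$ and all $R\ge1$,
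$$
\int_{|x-Y(u)|>R}e(u)\le C\,\dd(u)+CR^{-2\gamma}.
$$
\end{proposition}

The proof is given in Appendix \ref{app:tail}. The point of this estimate is that it is linear in $\dd(u)$. Such a bound could fail for the squared distance to $\cG(p)$ if the minimizers were degenerate.

\section{Proof of the bootstrap estimate}\label{sec:boot}

We now prove Proposition \ref{prop:boot}. Throughout, $t\in[t^*,S_n]$, so that \eqref{B1} and \eqref{B2} hold. The parameter $\eps$ is fixed at the very end, and $T_0$ is taken large depending on $\eps$.

Let $b,g,K$ be given by Lemma \ref{lem:Mor}. We flatten the weights near the waves by setting
$$
\mathbf b=\chi_0^2\,b+\sum_{j=1}^N\chi_j^2\,c_j,\qquad \mathbf g=\chi_0^2\,g .
$$
The localized action is
$$
D(t)=E(u)-M_{\mathbf b,\mathbf g}(v(t))-\sum_{j=1}^N\big(\Em(|p_j|)-c_j\cdot p_j\big).
$$
At time $S_n$, the $j$-th term of the data is supported where $\mathbf b=c_j$ and $\mathbf g=0$. Hence, by \eqref{data},
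\begin{equation}\label{DS}
|D(S_n)|\le C_\eps S_n^{-3}.
\end{equation}
We also introduce the energy and the action of the exterior part $v_0=\chi_0v$:
$$
H_0=H(v_0)+\frac14\int_{|x|>Kt}\eta^2,\qquad \cF_0=H_0-M_{b,g}(v_0).
$$
By Lemma \ref{lem:Mor}, assuming as we may that $c_0\le1$,
\begin{equation}\label{F0}
\cF_0\ge c_0H_0\ge0,\qquad \cQ_{b,g}(v_0)\le\kappa\cF_0 .
\end{equation}

\subsection{Estimates away from the waves}
Let $\Omega_K=\Omega(t)\cap\{|x|\le Kt\}$ and $\varpi=\sum_j|x-c_jt|^{-1}$.

\begin{lemma}\label{lem:ext}
For $T_0$ large,
\begin{equation}\label{ext}
\int_{\Omega_K}\big(|\nabla v|^2+a^2+\varpi^2|v|^2\big)\le Ct^{-\mu},\qquad \int_{\Omega_K}\big(|a||v|^2+|v|^4\big)\le\eps\,t^{-\mu}.
\end{equation}
\end{lemma}

\begin{proof}
By the Poincar\'e inequality on an annulus and scaling, the restriction of $v$ to $\Omega(t)$ can be extended inside each ball $B(c_jt,\delta t)$ to a function $\tilde v$ with $\|\nabla\tilde v\|_{L^2}\le C\|\nabla v\|_{L^2(\Omega(t))}$. The constant does not depend on $\delta$ or $t$. The Sobolev and Hardy inequalities for $\tilde v$ give
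$$
\|v\|_{L^6(\Omega(t))}+\|\varpi v\|_{L^2(\Omega(t))}\le C\cE^{1/2}\le Ct^{-\mu/2}.
$$
By H\"older's inequality, $\||v|^2\|_{L^2(\Omega_K)}\le Ct^{\frac12-\mu}$. Since $\sqrt2a=\eta-|v|^2$ and $\mu>2$, we get $\|a\|_{L^2(\Omega_K)}\le Ct^{-\mu/2}$. The second integral in \eqref{ext} is then at most $Ct^{\frac12-\frac{3\mu}2}$, which is smaller than $\eps t^{-\mu}$ for $t$ large.
\end{proof}

We will repeatedly use that, by \eqref{chi},
\begin{equation}\label{comm}
|\nabla(\chi_i(x/t)v)-\chi_i(x/t)\nabla v|\le C\eps\,\varpi|v| .
\end{equation}
The left-hand side is supported in the annuli $A_j=\{\delta t\le|x-c_jt|\le\eps t\}\subset\Omega_K$. On these annuli, $1/t\le\varpi$.

\subsection{Monotonicity}

\begin{proposition}[Monotonicity]\label{prop:mono}
We have
$$
-tD'(t)\le\kappa\cF_0(t)+C\eps\,t^{-\mu}.
$$
\end{proposition}

\begin{proof}
The energy is conserved, so $-tD'=t\frac d{dt}M_{\mathbf b,\mathbf g}(v)$. The functions $D\mathbf b$ and $\mathbf g$, evaluated at $x/t$, are supported in $\Omega_K$.

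On $B(c_j,\eps)$ we have $\mathbf b=c_j+\chi_0^2(y-c_j)$, and $g$ is constant. Hence, by \eqref{chi}, on $A_j$,
\begin{equation}\label{coef}
D\mathbf b=\chi_0^2Db+O(\eps),\qquad \frac{\nabla\mathbf g}t=O(\eps\varpi),\qquad \frac{\Delta\mathbf g}{t^2}=O(\eps\varpi^2).
\end{equation}
In particular, $D\mathbf b$ and $\mathbf g$ are bounded uniformly in $\eps$. By Lemmas \ref{lem:vir} and \ref{lem:ext},
$$
-tD'=\cQ_{\mathbf b,\mathbf g}(v)+O(\eps t^{-\mu})+O(C_\eps t^{-2-\mu}),
$$
and the last term is absorbed by the previous one for $T_0$ large.

We compare the integrands of $\cQ_{\mathbf b,\mathbf g}(v)$ and $\cQ_{b,g}(v_0)$. Both vanish on the balls $B(c_jt,\delta t)$, and they coincide outside the balls $B(c_jt,\eps t)$. On $A_j$ we have $|y|\le1$, and by \eqref{comm} and \eqref{coef} they differ by at most $C\eps(|\nabla v|^2+a^2+\varpi^2|v|^2)$. So
$$
\cQ_{\mathbf b,\mathbf g}(v)=\cQ_{b,g}(v_0)+O(\eps t^{-\mu}),
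$$
and we conclude with \eqref{F0}.
\end{proof}

\subsection{Energy and momentum expansion}

\begin{lemma}\label{lem:exp}
We have
\begin{gather}
\cE=\sum_{j=1}^N\int_{\Omega(t)}e(u_j)+H_0+O(\eps t^{-\mu}),\label{exp1}\\
E(u)-M_{\mathbf b,\mathbf g}(v)=\sum_{j=1}^N\big(E(u_j)-c_j\cdot P(u_j)\big)+\cF_0+O(\eps t^{-\mu}).\label{exp2}
\end{gather}
\end{lemma}

\begin{proof}
For $|x|>Kt$ we have $v_0=v$ and $u_j=1$, so this region contributes equally to both sides of \eqref{exp1}. On $\Omega_K$, by Lemma \ref{lem:ext}, we can replace $e(u)$ and $e(u_j)$ by the quadratic densities $e_2(v)$ and $e_2(v_j)$ of \eqref{e2}, at the cost of $O(\eps t^{-\mu})$. Since $\sum_i\chi_i^2=1$,
$$
\sum_{i=0}^Ne_2(v_i)=e_2(v)+\frac1{2t^2}\sum_{i=0}^N|\nabla\chi_i|^2|v|^2=e_2(v)+O(\eps^2\varpi^2|v|^2).
$$
This proves \eqref{exp1}.

On $B(c_jt,\delta t)$ we have $u_j=u$, and $v_i=0$ for $i\ne j$. So \eqref{exp1} yields
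$$
E(u)=\sum_jE(u_j)+H_0+O(\eps t^{-\mu}).
$$
Next, let $\Pi_j=\int\chi_j^2\,a\nabla\beta$. By \eqref{comm} and \eqref{ext},
\begin{equation}\label{Pi}
P(u_j)=\Pi_j+O(\eps t^{-\mu}),\qquad M_{\chi_0^2b,\chi_0^2g}(v)=M_{b,g}(v_0)+O(\eps t^{-\mu}).
\end{equation}
As $M_{\mathbf b,\mathbf g}(v)=M_{\chi_0^2b,\chi_0^2g}(v)+\sum_jc_j\cdot\Pi_j$, we obtain \eqref{exp2}.
\end{proof}

\subsection{Control of the momenta}

\begin{lemma}\label{lem:mom}
For $1\le j\le N$ and $T_0$ large,
\begin{gather}
|P(u_j)-p_j|\le C_\eps t^{-\mu},\label{mom1}\\
\big|\Em(|P(u_j)|)-\Em(|p_j|)-c_j\cdot(P(u_j)-p_j)\big|\le\eps\,t^{-\mu}.\label{mom2}
\end{gather}
\end{lemma}

\begin{proof}
For a unit vector $\mathbf e$, apply Lemma \ref{lem:vir} with the weights $(\chi_j^2\mathbf e,0)$. All the integrands are supported in $A_j$, so Lemma \ref{lem:ext} gives $|t\Pi_j'|\le C_\eps t^{-\mu}$. Moreover $|\Pi_j(S_n)-p_j|\le C_\eps S_n^{-3}$ by \eqref{data}. Integrating on $[t,S_n]$ and using \eqref{Pi}, we get \eqref{mom1}.

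Since $p_j$ is admissible, the function $p\mapsto\Em(|p|)$ is differentiable at $p_j$, with gradient $c_j$. The left-hand side of \eqref{mom2} is therefore $o(|P(u_j)-p_j|)$, and \eqref{mom2} follows from \eqref{mom1} for $T_0$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boot}}
By \eqref{exp2} and \eqref{mom2},
\begin{equation}\label{Dexp}
D(t)=\sum_{j=1}^N\dd(u_j)+\cF_0+O(\eps t^{-\mu}).
\end{equation}
The defects are nonnegative, so Proposition \ref{prop:mono} gives
$$
-tD'\le\kappa D+C\eps\,t^{-\mu},\qquad\text{that is,}\qquad -(t^\kappa D)'\le C\eps\,t^{\kappa-\mu-1}.
$$
We integrate on $[t,S_n]$, using $\kappa<\mu<3$ and \eqref{DS}:
$$
t^\kappa D(t)\le C_\eps S_n^{\kappa-3}+\frac{C\eps}{\mu-\kappa}\,t^{\kappa-\mu}\le C\eps\,t^{\kappa-\mu}
$$
for $T_0$ large. By \eqref{Dexp} and \eqref{F0}, it follows that
\begin{equation}\label{final}
\sum_{j=1}^N\dd(u_j)+H_0\le C\eps\,t^{-\mu}.
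\end{equation}

By \eqref{B2}, $\Omega(t)\subset\{|x-x_j(t)|>\delta t/2\}$. By \eqref{B1}, Proposition \ref{prop:tail} applies to $u_j$, and gives
$$
\int_{\Omega(t)}e(u_j)\le C\dd(u_j)+C(\delta t)^{-2\gamma}\le C\eps\,t^{-\mu}
$$
for $T_0$ large, because $2\gamma>\mu$. Together with \eqref{exp1} and \eqref{final}, this shows that $\cE(t)\le C\eps\,t^{-\mu}$.

The constant $C$ does not depend on $\eps$. We fix $\eps$ so that $C\eps\le\frac12$, and then $T_1$ so that all the requirements above hold for $T_0\ge T_1$. The second estimate in \eqref{boot} follows from \eqref{final} and \eqref{mom1}. \qed

\appendix

\section{Weak continuity of the flow}\label{app:weak}

\begin{proof}[Proof of Lemma \ref{lem:weak}]
The functions $v^n=u^n-1$ are bounded in $L^\infty(\R:\dot H^1\cap L^6)$. The nonlinear terms $\eta(u^n)u^n$ are bounded in $L^2+L^{3/2}\subset H^{-1}$, so $\partial_tv^n$ is bounded in $L^\infty(\R:H^{-1})$. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence of $(u^n)$ converges to some $U=1+V$ in $C([-T,T]:L^q(B(0,T)))$, for all $T$ and all $q<6$.

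It follows that $U(t)\in X$ with bounded energy, that the weak convergences in the statement hold for every $t$, and that $U$ solves \eqref{GP} in the sense of distributions.

Let $\tilde U=1+\tilde V\in C(\R:X)$ be the solution of \cite{Ge} with $\tilde U(0)=U(0)$, and let $h=U-\tilde U$. On bounded time intervals, $h$ is bounded in $\dot H^1$ and in $H^{-1}$, hence in $H^1$. It satisfies $h(0)=0$ and
$$
|\sqrt2\,i\,\partial_th+\Delta h|\le C\big(1+|V|^2+|\tilde V|^2\big)|h| ,
$$
where $|V|^2+|\tilde V|^2$ is bounded in $L^3$. On an interval $I$ containing a time at which $h$ vanishes, the Strichartz estimates give
$$
\|h\|_{L^\infty_IL^2}+\|h\|_{L^4_IL^3}\le C|I|\,\|h\|_{L^\infty_IL^2}+C|I|^{1/2}\|h\|_{L^4_IL^3}.
$$
So $h=0$ on $I$ if $|I|$ is smaller than a fixed constant. By iteration, $U=\tilde U$.
\end{proof}

\section{Proof of the weighted estimate for the sound waves}\label{app:Mor}

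\begin{proof}[Proof of Lemma \ref{lem:Mor}]
\emph{First step: the weights.} Let $f_1$ be a smooth, concave, nondecreasing function on $[0,\infty)$, with $f_1(\rho)=\rho$ on $[0,\rho_1]$, and equal to a constant $\rho_0$ on $[1,\infty)$. Then $\rho_0<1$. Let $f_2$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[K,\infty)$, with
$$
|f_2'(\rho)|\le\frac{1-\rho_0}{2(1+\rho)} .
$$
Such a function exists for $K$ large, since $(1+\rho)^{-1}$ is not integrable. The product $f=f_1f_2$ satisfies
\begin{equation}\label{f1}
0\le f\le\min(\rho,\rho_0),\qquad -\frac12\le f'\le\frac f\rho\le1,
\end{equation}
and also
\begin{equation}\label{f2}
f'(1-\rho)\le1-f,\qquad f'(1+\rho)\le1+f .
\end{equation}
The second inequality in \eqref{f2} follows from $f'\le f/\rho\le1$. For the first one, if $\rho\le1$ then $f'(1-\rho)\le1-\rho\le1-f$, and if $\rho\ge1$ then $f'(1-\rho)\le1-\rho_0\le1-f$.

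With $\rho=|y|$, and $\sigma\in[0,\frac14]$ to be chosen, we set
$$
b=f(\rho)\frac y\rho,\qquad g=(1+\sigma)\frac{f(\rho)}\rho .
$$
The matrix $Db$ is symmetric. Its eigenvalues are $f'$ in the radial direction and $f/\rho$ in the two angular directions. Moreover,
$$
g-\frac12\dv b=-\frac{f'}2+\sigma\frac f\rho,\quad (y\cdot\nabla)b=f'y,\quad g+y\cdot\nabla g=(1+\sigma)f',\quad\Delta g=(1+\sigma)\frac{f''}\rho .
$$
We write $\cQ_{b,g}=\cQ^1_\sigma+\cQ^2_\sigma$, where $\cQ_\sigma^2$ collects the terms of \eqref{defQ} that contain $\nabla a$. We also write
$$
H-M_{b,g}=\mathcal A_\sigma+\frac14\int|\nabla a|^2,\qquad \mathcal A_\sigma=\mathcal B-M_{b,g},\qquad \mathcal B=\frac12\int|\nabla\beta|^2+\frac12\int_{|x|\le Kt}a^2 .
$$

\emph{Second step: the terms in $\nabla a$.} By \eqref{f1},
\begin{equation}\label{Q2}
\cQ^2_\sigma\le\frac12\int\Big(\frac f\rho+\frac{f'}2-\sigma\frac f\rho\Big)|\nabla a|^2\le(3-2\sigma)\,\frac14\int|\nabla a|^2 .
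\end{equation}

\emph{Third step: the other terms when $\sigma=0$.} Let $r=|x|$, let $\nabla_\perp$ be the angular part of the gradient, and let $w=\partial_r\beta+\beta/r$. For a smooth function $F(r)$ which is constant near $0$ and near infinity, an integration by parts in polar coordinates gives
$$
\int Fw^2=\int F(\partial_r\beta)^2-\int\frac{F'(r)}r\beta^2 .
$$
We use this with $F=1$ and with $F(r)=f'(r/t)$. Since $\beta/t=\rho\beta/r$, we obtain
\begin{align*}
\mathcal A_0&=\int\Big[\frac12\big(w^2+a^2\mathbf 1_{\rho\le K}\big)-f\,aw+\frac12|\nabla_\perp\beta|^2\Big],\\
\cQ^1_0&=\int\Big[\frac{f'}2(w^2+a^2)-\rho f'aw+\Big(\frac f\rho-\frac{f'}2\Big)|\nabla_\perp\beta|^2\Big].
\end{align*}
As $0\le f\le\rho_0$, we have $\mathcal A_0\ge(1-\rho_0)\mathcal B$. For any real $s$,
$$
\frac12(w^2+a^2)-s\,aw=\frac{1-s}4(w+a)^2+\frac{1+s}4(w-a)^2 .
$$
By \eqref{f2}, the part of the integrand of $\cQ_0^1$ involving $(w,a)$ is thus bounded by the corresponding part of the integrand of $\mathcal A_0$, which is nonnegative. By \eqref{f1}, $f/\rho-f'/2\le5/4$. Therefore
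$$
\cQ^1_0\le\frac52\mathcal A_0 .
$$

\emph{Last step: the choice of $\sigma$.} Hardy's inequality gives $\|\beta/t\|_{L^2(|x|\le Kt)}\le2K\|\nabla\beta\|_{L^2}$. Hence
$$
|\mathcal A_\sigma-\mathcal A_0|+|\cQ^1_\sigma-\cQ^1_0|\le C\sigma\mathcal B\le C'\sigma\mathcal A_0,
$$
with constants depending only on $f$. For $\sigma>0$ small enough, we get $\mathcal A_\sigma\ge\frac12(1-\rho_0)\mathcal B$ and $\cQ^1_\sigma\le(3-2\sigma)\mathcal A_\sigma$. With \eqref{Q2}, this proves the lemma for $\kappa=3-2\sigma$ and $c_0=\frac12(1-\rho_0)$.
\end{proof}

\section{Proof of the exterior coercivity}\label{app:tail}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
We may translate $u$ so that $Y(u)=0$. By Lemma \ref{lem:mod}(2) and the compactness of $\cK$, it is enough to prove the estimate for $u\in1+H^1$ in a small $d$-neighbourhood of a given $Q\in\cK$. On such a neighbourhood, $E(u)$ and $\|v\|_{L^6}$ are bounded. We write
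$$
\alpha=\frac a{\sqrt2},\qquad \nu=\frac\eta{\sqrt2},\qquad Z=(\nu,\nabla a,\nabla\beta),\qquad J=\operatorname{Im}(\bar u\nabla u)=\nabla\beta+\alpha\nabla\beta-\beta\nabla\alpha .
$$
Then $e(u)$ is comparable to $|Z|^2$, and $J$ is bounded in $L^2+L^{3/2}$.

\emph{First step: an approximate Euler--Lagrange equation.} For $\psi=\psi_1+i\psi_2\in H^1$,
$$
P'(u)\psi=\sqrt2\int(\psi_1\nabla\beta-\psi_2\nabla\alpha)\in\R^3 .
$$
No directional derivative of $Q$ vanishes identically, so $P'(Q)$ maps $C_c^\infty$ onto $\R^3$. Choose $\psi^1,\psi^2,\psi^3\in C_c^\infty$ such that the vectors $P'(Q)\psi^l$ form a basis. For $u$ near $Q$, the vectors $P'(u)\psi^l$ still form a basis, and we define $c=c(u)\in\R^3$ by
$$
E'(u)\psi^l=c\cdot P'(u)\psi^l,\qquad l=1,2,3 .
$$
This vector depends continuously on $u$, and equals the velocity of $Q$ when $u=Q$. So $|c|\le c_*<1$ near $Q$.

Let $\psi\in H^1$, and let $\phi\in C_c^\infty$ be real, with
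$$
\|\psi\|_{H^1}+\|\nabla\phi\|_{L^2}+\|\nabla\phi\|_{L^3}\le1 .
$$
We consider the curve
$$
u_s=e^{is\phi}\Big(u+s\psi+s\sum_l\tau_l\psi^l\Big),\qquad|s|\le1 .
$$
For any $\tilde u\in1+H^1$, we have the exact formulas
\begin{gather*}
E(e^{is\phi}\tilde u)=E(\tilde u)+s\int J(\tilde u)\cdot\nabla\phi+\frac{s^2}2\int|\tilde u|^2|\nabla\phi|^2,\\
P(e^{is\phi}\tilde u)=P(\tilde u)+s\int\nu(\tilde u)\nabla\phi .
\end{gather*}
We choose the numbers $\tau_l=O(1)$ so that $\frac d{ds}P(u_s)=0$ at $s=0$. By the formulas above and the H\"older and Sobolev inequalities, $E(u_s)-E(u)$ and $P(u_s)-P(u)$ are polynomials in $s$ of bounded degree, with bounded coefficients. Only the bounds on $E(u)$ and $\|v\|_{L^6}$ are used here.

Let $\Lambda$ be the derivative of $E(u_s)$ at $s=0$. Since $\dd(u_s)\ge0$ and $\Em$ is Lipschitz,
$$
0\le\dd(u)+\Lambda s+Cs^2\qquad\text{for }|s|\le1 .
$$
As $\dd(u)$ is bounded, this gives $|\Lambda|\le C\dd(u)^{1/2}$. Now $\Lambda$ is also the derivative of $E(u_s)-c\cdot P(u_s)$ at $s=0$, and the $\psi^l$ do not contribute to this derivative. Taking first $\phi=0$ and then $\psi=0$, we find
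\begin{gather}
\Big\|-\frac12\Delta a+\nu(1+\alpha)-c\cdot\nabla\beta\Big\|_{H^{-1}}+\big\|-\Delta\beta+\eta\beta+c\cdot\nabla a\big\|_{H^{-1}}\le C\dd(u)^{1/2},\label{EL1}\\
\Big|\int(J-\nu c)\cdot\nabla\phi\Big|\le C\dd(u)^{1/2}\big(\|\nabla\phi\|_{L^2}+\|\nabla\phi\|_{L^3}\big).\label{EL2}
\end{gather}

\emph{Second step: a convolution equation.} Let $\ell\in C_c^\infty(\R^3)$ be radial and equal to $1$ near $0$. By density, \eqref{EL2} applies to functions $\phi\in\dot H^1$ whose Fourier transform is supported in a fixed ball. For these, $\|\nabla\phi\|_{L^3}\le C\|\nabla\phi\|_{L^2}$. By the Riesz representation theorem, there is a vector field $r_4$ such that
$$
\ell(-i\nabla)\dv(J-\nu c+r_4)=0,\qquad\|r_4\|_{L^2}\le C\dd(u)^{1/2}.
$$
We combine this with \eqref{EL1} and with the identity $\nu=a+|v|^2/\sqrt2$. The result is the system
\begin{equation}\label{syst}
\begin{gathered}
-\frac12\Delta a+\nu-c\cdot\nabla\beta=F_1,\qquad -\Delta\beta+c\cdot\nabla a=F_2,\qquad \nabla\nu-\nabla a=F_3,\\
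\ell(-i\nabla)(-\Delta\beta+c\cdot\nabla\nu)=\ell(-i\nabla)\dv F_4,
\end{gathered}
\end{equation}
where $F=(F_1,\dots,F_4)$ can be written as
\begin{equation}\label{F}
F=r+G,\qquad\|r\|_{H^{-1}}\le C\dd(u)^{1/2},\qquad|G|\le C|v||Z| .
\end{equation}
Eliminating $a$, we obtain
\begin{align*}
\Big(1-\frac12\Delta\Big)\nu-c\cdot\nabla\beta&=I_1:=F_1-\frac12\dv F_3,\\
-\Delta\beta+c\cdot\nabla\nu&=I_2:=\ell(-i\nabla)\dv F_4+(1-\ell(-i\nabla))(F_2+c\cdot F_3).
\end{align*}
In Fourier variables, the determinant of this system is
$$
\Gamma(\xi)=|\xi|^2\Big(1+\frac12|\xi|^2\Big)-(c\cdot\xi)^2 ,
$$
which is comparable to $|\xi|^2\langle\xi\rangle^2$ because $|c|\le c_*$. Hence
$$
\hat\nu=\frac{|\xi|^2\hat I_1+i(c\cdot\xi)\hat I_2}{\Gamma},\qquad
\widehat{\nabla\beta}=i\xi\,\frac{(1+\frac12|\xi|^2)\hat I_2-i(c\cdot\xi)\hat I_1}{\Gamma}.
$$
The first and third equations of \eqref{syst} also give
$$
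\Big(1-\frac12\Delta\Big)\nabla a=\nabla F_1-F_3+\nabla(c\cdot\nabla\beta).
$$
The multiplier sending $F$ to $I_1$ is $O(\langle\xi\rangle)$. The one sending $F$ to $I_2$ is $O(|\xi|/\langle\xi\rangle)$; this vanishing at $\xi=0$ is what \eqref{EL2} provides. Therefore
\begin{equation}\label{conv}
Z=\mathfrak m(-i\nabla)(1-\Delta)^{-1/2}F,
\end{equation}
where the matrix $\mathfrak m$ is smooth away from $0$ and satisfies $|\nabla^k\mathfrak m(\xi)|\le C_k|\xi|^{-k}$ for all $k$, uniformly for $|c|\le c_*$.

\emph{Third step: the weighted bound.} Let $W(x)=\min(1+|x|,R)^\gamma$. Since $2\gamma<3$, the weight $W^2$ belongs to the Muckenhoupt class $A_2(\R^3)$, with a constant independent of $R$. Multipliers such as $\mathfrak m$ are bounded on $L^2$ with an $A_2$ weight, with a norm controlled by the $A_2$ constant and finitely many of the $C_k$ \cite{KW}.

Next, $W(x)\le W(x')(1+|x-x'|)^\gamma$. The kernel of $(1-\Delta)^{-1/2}$ is $O(|x|^{-2})$ near $0$ and decays exponentially, so its product with $(1+|x|)^\gamma$ belongs to $L^{6/5}$. Young's inequality gives
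$$
\|W(1-\Delta)^{-1/2}G\|_{L^2}\le C\|WG\|_{L^{3/2}} .
$$
For the term $r$ we simply use $W\le R^\gamma$. By \eqref{conv}, \eqref{F} and H\"older's inequality, for every $R_0\ge1$,
$$
\|WZ\|_{L^2}\le CR^\gamma\dd(u)^{1/2}+C\|v\|_{L^6(|x|>R_0)}\|WZ\|_{L^2}+CR_0^\gamma ,
$$
with $C$ independent of $R$ and $R_0$.

We choose $R_0$ large, and then shrink the neighbourhood of $Q$, so that $C\|v\|_{L^6(|x|>R_0)}\le\frac12$. The norm $\|WZ\|_{L^2}$ is finite because $W$ is bounded, so the second term can be absorbed. Since $W=R^\gamma$ for $|x|>R$, we conclude that
$$
\int_{|x|>R}e(u)\le CR^{-2\gamma}\|WZ\|_{L^2}^2\le C\dd(u)+CR^{-2\gamma}. \qedhere
$$
\end{proof}

\end{document}
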